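\documentclass[11pt]{article}

\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\title{Classification and Rigidity of Half-Harmonic Singularities\\ in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study minimizers and stable critical points of the energy
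\[
 \iint\frac{|u(x)-u(y)|^2}{|x-y|^4}\dd x\dd y,
 \qquad u:\R^3\to\Sph^2.
\]
Millot and Pegon showed that the singularities of minimizers are isolated. They
also classified the singularities of minimizers from the plane into the circle.
We classify them for maps from $\R^3$ into $\Sph^2$: up to an orthogonal
transformation, $x/|x|$ is the only nonconstant stable zero-homogeneous
half-harmonic map. This gives the Brezis--Coron--Lieb theorem for the
half-Laplacian. In particular, all singularities of minimizers have degree
$\pm1$, and every nonconstant entire minimizer is a radial projection.
\end{abstract}

\section{Introduction}\label{sec:introduction}

A half-harmonic map in an open set $\Omega\subset\R^3$ is a critical point of
\[
 E(u;\Omega)=\frac1{2\pi^2}
 \iint_{(\R^3\times\R^3)\setminus(\Omega^c\times\Omega^c)}
 \frac{|u(x)-u(y)|^2}{|x-y|^4}\dd x\dd y
\]
among maps $u:\R^3\to\Sph^2$. Its Euler equation says that
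$(-\Delta)^{1/2}u$ is parallel to $u$. Such maps were introduced on the line by
Da Lio and Rivi\`ere \cite{DaLioRiviere}, and studied in higher dimensions in
\cite{Moser,MillotSire,MillotPegon,MPS}. They are the static solutions of the
half-wave map equation \cite{LenzmannSchikorra}. Through the Poisson extension
they are also the traces of harmonic maps with a free boundary on the sphere,
for which partial regularity goes back to Hardt--Lin \cite{HardtLin} and
Duzaar--Steffen \cite{DuzaarSteffen}. This theory shows that a minimizer is
modelled, near a singular point, on a zero-homogeneous minimizer. It does not
say which homogeneous maps occur.

For the Dirichlet energy, Brezis, Coron, and Lieb \cite{BCL} proved that the
only nonconstant minimizing tangent maps from $\R^3$ to $\Sph^2$ are
\begin{equation}\label{eq:hedgehog}
 u(x)=R\frac{x}{|x|},\qquad R\in O(3).
\end{equation}
Millot and Pegon \cite{MillotPegon} proved the corresponding statement for
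half-harmonic maps from $\R^2$ to $\Sph^1$. They also showed that minimizers
with values in $\Sph^2$ are smooth in dimension two and have a locally finite
singular set in dimension three. Both classifications start from an explicit
list of all candidates, namely rational maps in \cite{BCL} and finite Blaschke
products in \cite{MillotPegon}. No such list is available for half-harmonic
cones in $\R^3$, and to our knowledge the form and the degree of their
singularities have remained unknown.

We determine both. Stability is defined in Section~\ref{sec:preliminaries}.

\begin{theorem}\label{thm:main}
Let $u\in H^{1/2}_{\loc}(\R^3;\Sph^2)$ be a zero-homogeneous stable
half-harmonic map. Then $u$ is constant or has the form \eqref{eq:hedgehog}.
\end{theorem}

The theorem assumes no regularity away from the origin, no stationarity, and no
condition on the degree. Its analogue for the Dirichlet energy is false,
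because there the cone over every rational map is stable. For minimizers we
obtain the following description.

\begin{theorem}\label{thm:minimizers}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $u$ be minimizing in a bounded open set $\Omega\subset\R^3$, and let
$x_0\in\Omega$ be a singular point. Then every tangent map of $u$ at $x_0$ has
the form \eqref{eq:hedgehog}, and $u$ has degree $\pm1$ on small spheres
around $x_0$.
\item A map $u:\R^3\to\Sph^2$ is minimizing in every ball if and only if it is
constant or $u(x)=R(x-x_0)/|x-x_0|$ for some $R\in O(3)$ and $x_0\in\R^3$.
\item There is a universal $c_*>0$ such that any two distinct singular points
of a minimizer in $\Omega$ satisfy
$|x_1-x_2|\ge c_*\dist(x_1,\partial\Omega)$.
\end{enumerate}
\end{theorem}

Few classifications of this kind are known even for the Dirichlet energy.
Besides \cite{BCL}, there is the case of stable tangent maps from $\R^4$ to
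$\Sph^3$ \cite{Nakajima,LinWang}, and the recent work of Gianocca, Guerra, and
Ziener on complex projective targets \cite{GGZ}. Averaging the second variation
over the conformal fields of the target is a classical device; see
Schoen--Uhlenbeck \cite{SchoenUhlenbeck}. X.~Li \cite{Li} corrected these fields
by Killing fields built from the mean value of the map, and obtained optimal
regularity for stable harmonic maps into spheres. We use his test fields, with
a different coefficient in the correction.

The proof has three parts.

\paragraph{A sharp stability inequality.}
We restrict a stable cone to $\Sph^2$ and test its stability with the corrected
conformal fields. For the target $\Sph^2$, the terms of the size of the energy
cancel in the average. The nonlocal energy leaves, however, a negative quartic
term in $|u(x)-u(y)|$. Comparing $|u(x)-u(y)|^2$ with a multiple of $|x-y|^2$
turns this term into an inequality for the spherical harmonic coefficients of
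$u$, in which \eqref{eq:hedgehog} gives equality. If $u$ has mean zero, the
inequality forces $u$ to be linear. It also excludes means of length in
$(0,2/3]$.

\paragraph{The conservation law.}
The inequality alone does not exclude maps close to a constant. For them we use
the equation in the form $u\wedge(-\Delta)^{1/2}u=0$; see
\cite{DaLioRiviere,MazowieckaSchikorra} for its role in regularity theory.
Bernstein's inequality for trigonometric polynomials gives an explicit
commutator estimate, which bounds the low frequencies of $u$ by quadratic
quantities. This rules out the remaining values of the mean.

\paragraph{Rigidity of minimizers.}
A nonconstant entire minimizer has degree $\pm1$ at infinity, so it has a
singular point. The densities at this point and at infinity agree, and the
monotonicity formula centered there makes the map homogeneous. This is the
argument of Almgren and Lieb \cite{AlmgrenLieb} for the Dirichlet energy.
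Deng, Li, Liu, and Ma \cite{DLLM} combine a topologically forced singularity,
a sharp density bound, and monotonicity in the same way for constraint maps.

\medskip
The dimension and the order of the operator enter through one coincidence. The
critical homogeneity in the Hardy inequality for $(-\Delta)^{1/2}$ in $\R^3$ is
$-1$, which is also the homogeneity of $\partial_i(x/|x|)$. This is why the
stability inequality is sharp. We make no claim about other dimensions or
orders.

Section~\ref{sec:preliminaries} reduces the problem to two quadratic forms on
$\Sph^2$ and computes their spectra. Section~\ref{sec:stability} proves the
stability inequality. Theorem~\ref{thm:main} is proved in
Section~\ref{sec:classification}, and Theorem~\ref{thm:minimizers} in
Section~\ref{sec:rigidity}.

\section{Preliminaries}\label{sec:preliminaries}

We write $D_r(x_0)$ for the open ball in $\R^3$, $D_r=D_r(0)$, and
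\[
 \cE(f,g)=\frac1{2\pi^2}\iint_{\R^3\times\R^3}
 \frac{(f(x)-f(y))\cdot(g(x)-g(y))}{|x-y|^4}\dd x\dd y
\]
for the bilinear form of $(-\Delta)^{1/2}$. A map $u:\R^3\to\Sph^2$ is
\emph{minimizing in $\Omega$} if $E(u;\Omega)<\infty$ and
$E(u;\Omega)\le E(\widetilde u;\Omega)$ for every $\Sph^2$-valued
$\widetilde u$ that agrees with $u$ outside a compact subset of $\Omega$.

Let $u\in H^{1/2}_{\loc}(\R^3;\Sph^2)$. A field
$V\in H^{1/2}\cap L^\infty(\R^3;\R^3)$ is \emph{admissible} if it has compact
support and $V\cdot u=0$ almost everywhere. We call $u$ a \emph{stable
half-harmonic map} if
\begin{equation}\label{eq:stable}
 \cE(u,V)=0,\qquad \cE(V,V)\ge\cE(u,|V|^2u)
 \qquad\text{for all admissible }V.
\end{equation}

\begin{lemma}\label{lem:min-stable}
A map that is minimizing in every ball satisfies \eqref{eq:stable}.
\end{lemma}

\begin{proof}
Put $\phi_\eps=(1+\eps^2|V|^2)^{-1/2}(u+\eps V)-u$. This field is supported in
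the support of $V$. Since $H^{1/2}\cap L^\infty$ is a Banach algebra,
$\phi_\eps=\eps V-\frac12\eps^2|V|^2u+O(\eps^3)$ in $H^{1/2}$. Minimality gives
$2\cE(u,\phi_\eps)+\cE(\phi_\eps,\phi_\eps)\ge0$. The terms of order $\eps$ and
$\eps^2$ yield \eqref{eq:stable}.
\end{proof}

From now until the end of Section~\ref{sec:classification}, integrals without a
domain are taken over $\Sph^2$ or $\Sph^2\times\Sph^2$ with respect to the
uniform \emph{probability} measure, and $\|\cdot\|$ is the corresponding $L^2$
norm. In a double integral we abbreviate $f=f(x)$ and $f'=f(y)$. For
$x,y\in\Sph^2$ set
\[
 d=\tfrac12|x-y|\in[0,1],\qquad h=1-x\cdot y=2d^2,
\]
and define the kernels
\[
 K=\frac1\pi\int_\R\frac{\dd t}{(\cosh t-x\cdot y)^2},
 \qquad
 N=\frac1\pi\int_\R\frac{(\cosh t-1)\dd t}{(\cosh t-x\cdot y)^2}.
\]
The mean of $(\cosh t-x\cdot y)^{-2}$ in $y$ is $\sinh^{-2}t$. Hence the mean
of $N$ in $y$ is
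\begin{equation}\label{eq:nu0}
 \nu_0=\frac1\pi\int_\R\frac{\cosh t-1}{\sinh^2t}\dd t=\frac2\pi.
\end{equation}

\begin{lemma}\label{lem:kernels}
For $x\ne y$,
\begin{equation}\label{eq:kernels}
 \frac{2}{3\pi d^3}\le K\le\frac1{4d^3},
 \qquad
 \frac{2}{3\pi d}\le N\le\frac1{4d^{3/2}}.
\end{equation}
\end{lemma}

\begin{proof}
The substitution $\sinh(t/2)=rd$ gives
\[
 K=\frac1{2\pi d^3}\int_\R\frac{\dd r}{(1+r^2)^2\sqrt{1+d^2r^2}},
 \qquad
 N=\frac1{\pi d}\int_\R\frac{r^2\dd r}{(1+r^2)^2\sqrt{1+d^2r^2}}.
\]
Both integrals decrease in $d$. At $d=1$ they equal $4/3$ and $2/3$, and at
$d=0$ the first equals $\pi/2$. For the last bound use
$1+d^2r^2\ge2d|r|$ and
\[
 \int_\R\frac{|r|^{3/2}\dd r}{(1+r^2)^2}
 =\Gamma(\tfrac54)\Gamma(\tfrac34)=\frac{\pi\sqrt2}4.\qedhere
\]
\end{proof}

Let $\cH$ be the space of bounded scalar or vector functions $f$ on $\Sph^2$
with $\iint K|f-f'|^2<\infty$. It contains the smooth functions and is closed
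under products. On $\cH$ define
\begin{align*}
 \cA(f,g)&=\frac12\iint K\,(f-f')\cdot(g-g')+\nu_0\int f\cdot g,\\
 \cB(f,g)&=\frac12\iint(K+N)\,(f-f')\cdot(g-g').
\end{align*}
Since $N$ is integrable with mean $\nu_0$,
\begin{equation}\label{eq:A-B}
 \cA(f,g)-\cB(f,g)=\iint N\,f\cdot g'.
\end{equation}

\begin{proposition}\label{prop:reduction}
Let $u$ be as in Theorem~\ref{thm:main}, and denote its restriction to $\Sph^2$
by the same letter. Then $u\in\cH$, and every $V\in\cH$ with $V\cdot u=0$
satisfies
\begin{align}
 \cB(u,V)&=0,\label{eq:EL}\\
 \cA(V,V)&\ge\cB(u,|V|^2u).\label{eq:link-stable}
\end{align}
\end{proposition}

\begin{proof}
Write two points of $\R^3$ as $e^sx$ and $e^{s+t}y$ with $x,y\in\Sph^2$. Then
\[
 \cE(f,g)=2\int_{\R^2}e^{2s+t}\iint
 \frac{\bigl(f(e^sx)-f(e^{s+t}y)\bigr)\cdot\bigl(g(e^sx)-g(e^{s+t}y)\bigr)}
 {(\cosh t-x\cdot y)^2}\dd s\dd t.
\]
The part of $K$ coming from $|t|\ge1$ is bounded. Thus the finiteness of the
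$H^{1/2}$ seminorm of $u$ on an annulus gives $u\in\cH$.

For $\psi\in C_c^\infty(\R)$ and $W\in\cH$, let $\psi W$ denote the field
$e^sx\mapsto\psi(s)W(x)$. Expanding the square and integrating in $x,y$ first,
we find
\begin{multline}\label{eq:polar}
 \cE(\psi W,\psi W)=2\int_{\R^2}e^{2s+t}\Bigl[
 \psi(s)\psi(s+t)\iint\frac{|W-W'|^2}{(\cosh t-x\cdot y)^2}\\
 +\frac{(\psi(s)-\psi(s+t))^2}{\sinh^2t}\|W\|^2\Bigr]\dd s\dd t.
\end{multline}
This is finite, so $\psi V$ is admissible. Next, write
\[
 \psi(s)W-\psi(s+t)W'
 =\frac{\psi(s)+\psi(s+t)}2(W-W')+\frac{\psi(s)-\psi(s+t)}2(W+W').
\]
The integral $\cE(u,\psi W)$ converges absolutely, and so does the contribution
of the first term. The contribution of the second term changes sign when $x$
and $y$ are exchanged, and therefore vanishes. This leaves
\begin{equation}\label{eq:polar-B}
 \cE(u,\psi W)=4\pi\,\cB(u,W)\int_\R e^{2s}\psi(s)\dd s,
\end{equation}
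which proves \eqref{eq:EL}.

Fix $\chi\in C_c^\infty(\R)$ with $\int_\R\chi^2=1$, and for $L\ge1$ take
$\psi(s)=L^{-1/2}e^{-s}\chi(s/L)$. By \eqref{eq:polar-B},
$\cE(u,\psi^2|V|^2u)=4\pi\cB(u,|V|^2u)$. With
$\varrho_L(t)=\int_\R\chi(s)\chi(s+t/L)\dd s$, formula \eqref{eq:polar} becomes
\[
 \cE(\psi V,\psi V)=2\int_\R\Bigl[
 \varrho_L(t)\iint\frac{|V-V'|^2}{(\cosh t-x\cdot y)^2}
 +\frac{2(\cosh t-\varrho_L(t))}{\sinh^2t}\|V\|^2\Bigr]\dd t.
\]
We have $0\le1-\varrho_L(t)\le\min\{2,Ct^2/L^2\}$. By dominated convergence and
\eqref{eq:nu0}, the right side tends to $4\pi\cA(V,V)$ as $L\to\infty$. Now
\eqref{eq:link-stable} follows from \eqref{eq:stable}.
\end{proof}

We turn to the spectra. Let $f=\sum_{\ell\ge0}f_\ell$ be the expansion in
spherical harmonics, and let $P_\ell=P_\ell(x\cdot y)$ be the Legendre
polynomials. If $M\ge0$ depends only on $x\cdot y$, then the Funk--Hecke formula,
applied to truncations of $M$, and monotone convergence give
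\begin{equation}\label{eq:Funk}
 \frac12\iint M|f-f'|^2=\sum_{\ell\ge1}\|f_\ell\|^2\iint M(1-P_\ell).
\end{equation}
Thus $\cA$ and $\cB$ are diagonal. We call their eigenvalues $a_\ell$ and
$b_\ell$, and put
\[
 \nu_\ell=a_\ell-b_\ell,\qquad \kappa_\ell=\iint Kh\,(1-P_\ell).
\]
By \eqref{eq:A-B}, $\iint Nf\cdot f'=\sum_{\ell\ge0}\nu_\ell\|f_\ell\|^2$.

Let $f$ be a spherical harmonic of degree $\ell$, extended zero-homogeneously.
For $0\le\alpha<2$ one has the classical formula
\begin{equation}\label{eq:Bochner}
 (-\Delta)^{1/2}\bigl(|x|^{-\alpha}f\bigr)
 =2\,\frac{\Gamma\bigl(\frac{\ell+3-\alpha}2\bigr)
 \Gamma\bigl(\frac{\ell+1+\alpha}2\bigr)}
 {\Gamma\bigl(\frac{\ell+2-\alpha}2\bigr)\Gamma\bigl(\frac{\ell+\alpha}2\bigr)}
 \,|x|^{-\alpha-1}f.
\end{equation}
For $\alpha>0$ it follows from the Fourier transform of $|x|^{-\alpha}f$
\cite[Chapter~IV, \S4]{SteinWeiss}, and for $\alpha=0$ by continuity. At a point
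$x\in\Sph^2$, the left side is the principal value integral
\[
 \frac1\pi\int_\R\int_{\Sph^2}
 \frac{e^tf(x)-e^{(1-\alpha)t}f(y)}{(\cosh t-x\cdot y)^2}\dd y\dd t.
\]
After symmetrization in $t$, this is the operator of $\cA$ when $\alpha=1$ and
that of $\cB$ when $\alpha=0$. Hence
$a_\ell=2\Gamma(\frac{\ell+2}2)^2/\Gamma(\frac{\ell+1}2)^2$, and
\begin{equation}\label{eq:recurrence}
 a_0=\frac2\pi,\qquad a_\ell a_{\ell+1}=(\ell+1)^2,\qquad
 a_\ell b_\ell=\ell(\ell+1),\qquad \frac{a_\ell}\ell\to1.
\end{equation}
In particular $a_1=\pi/2$, $b_1=4/\pi$, and
\begin{equation}\label{eq:nu1}
 \nu_1=\frac\pi2-\frac4\pi=0.29755\ldots<\frac3{10}.
\end{equation}

\begin{lemma}\label{lem:spectrum}
For every $\ell\ge1$,
\[
 0<\nu_\ell\le\frac1{2\ell+1},\qquad
 \ell+\frac14\le b_\ell\le\ell+\frac12,\qquad
 \kappa_\ell\ge\kappa_1=2\nu_1.
\]
In particular, $\nu_\ell\le\frac15<\nu_1$ for $\ell\ge2$.
\end{lemma}

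\begin{proof}
We first prove the Wallis-type bounds
\begin{equation}\label{eq:Wallis}
 \ell^2+\ell+\tfrac14\le a_\ell^2\le\ell^2+\ell+\tfrac12.
\end{equation}
Let $p_\ell>0$ satisfy $p_\ell/\ell\to1$, and put
$r_\ell=p_\ell p_{\ell+1}/(\ell+1)^2$. By \eqref{eq:recurrence},
\[
 \frac{a_{\ell+2}}{p_{\ell+2}}
 =\frac{r_\ell}{r_{\ell+1}}\,\frac{a_\ell}{p_\ell},
 \qquad \frac{a_\ell}{p_\ell}\to1.
\]
So $a_\ell\ge p_\ell$ if $(r_\ell)$ increases, and $a_\ell\le p_\ell$ if it
decreases. For $p_\ell=\ell+\frac12$ we have
$r_\ell=1-\frac14(\ell+1)^{-2}$. For $p_\ell^2=\ell^2+\ell+\frac12$ we have
$r_\ell^2=1+\frac14(\ell+1)^{-4}$. This proves \eqref{eq:Wallis}.

Since $\nu_\ell=(a_\ell^2-\ell^2-\ell)/a_\ell$, we get
\[
 \frac1{4a_\ell}\le\nu_\ell\le\frac1{2a_\ell}\le\frac1{2\ell+1}.
\]
Also $b_\ell\le\ell(\ell+1)/(\ell+\frac12)\le\ell+\frac12$. For the lower bound,
$b_1=4/\pi>5/4$, and $b_\ell=a_\ell-\nu_\ell\ge\ell+\frac12-\frac15$ when
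$\ell\ge2$.

Finally, $\iint K(1-P_\ell)=a_\ell-a_0$ and
\[
 h(1-P_\ell)=(1-P_1)+(1-P_\ell)
 -\frac{(\ell+1)(1-P_{\ell+1})+\ell(1-P_{\ell-1})}{2\ell+1}.
\]
By \eqref{eq:recurrence},
$(\ell+1)a_{\ell+1}+\ell a_{\ell-1}=(2\ell+1)(\ell^2+\ell+1)/a_\ell$. Therefore
\[
 \kappa_\ell=a_1-a_0+\nu_\ell-\frac1{a_\ell}.
\]
This gives $\kappa_1=2\nu_1<0.6$. For $\ell\ge2$ it gives
$\kappa_\ell\ge a_1-a_0-\frac3{4a_\ell}\ge\frac\pi2-\frac2\pi-\frac3{10}>0.63$.
\end{proof}

\section{The sharp stability inequality}\label{sec:stability}

In this section and the next, $u:\Sph^2\to\Sph^2$ belongs to $\cH$ and satisfies
\eqref{eq:EL} and \eqref{eq:link-stable}. Write its mean as
\[
 \int u=\mu p,\qquad 0\le\mu\le1,\qquad |p|=1,
\]
where $p$ is arbitrary if $\mu=0$. Set
\[
 z=u\cdot p,\qquad \zeta=z-\mu,\qquad w=u-zp,\qquad
 v=\|\zeta\|^2,\qquad \sigma^2=1-\mu^2.
\]
Both $\zeta$ and $w$ have mean zero, and
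\begin{equation}\label{eq:variance}
 \sum_{\ell\ge1}\|u_\ell\|^2=v+\|w\|^2=\sigma^2.
\end{equation}
We also use the two-point functions
\[
 c=u\cdot u',\qquad \delta=1-c=\tfrac12|u-u'|^2,\qquad Z=\zeta+\zeta'.
\]
The goal of the section is Proposition~\ref{prop:sharp}, which involves only
$\mu$, $v$, and the norms $\|u_\ell\|$.

\subsection{Conformal and Killing variations}

\begin{lemma}\label{lem:averaged}
For every $\beta\in\R$,
\begin{multline}\label{eq:averaged}
 \iint K\delta^2-\beta\iint N\delta Z
 -\beta^2\sum_{\ell\ge1}\nu_\ell\|\zeta_\ell\|^2
 +2\nu_0\mu(\beta-\mu)(1-\beta\mu)\\
 \le(2-2\beta\mu+\beta^2)\sum_{\ell\ge1}\nu_\ell\|u_\ell\|^2.
\end{multline}
\end{lemma}

\begin{proof}
For fields $V,W\in\cH$ orthogonal to $u$, define the symmetric form
\[
 Q(V,W)=\cB(V,W)-\cB\bigl(u,(V\cdot W)u\bigr).
\]
By \eqref{eq:A-B}, the stability condition \eqref{eq:link-stable} reads
\begin{equation}\label{eq:Q-stable}
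 Q(V,V)+\iint N\,V\cdot V'\ge0.
\end{equation}
Since $(u-u')\cdot(|V|^2u-|V'|^2u')=\delta(|V|^2+|V'|^2)$, we have
\begin{equation}\label{eq:Q-formula}
 Q(V,V)=\iint(K+N)\Bigl[\frac c2\bigl(|V|^2+|V'|^2\bigr)-V\cdot V'\Bigr].
\end{equation}
If $S$ is a constant antisymmetric matrix, then $SW+(Su\cdot W)u$ is orthogonal
to $u$. Hence \eqref{eq:EL} gives
\begin{equation}\label{eq:Killing}
 Q(Su,W)=-\cB\bigl(u,SW+(Su\cdot W)u\bigr)=0.
\end{equation}

Let $e_1,e_2,e_3$ be an orthonormal basis of $\R^3$, let $u^i=u\cdot e_i$, and
put
\[
 Y_i=e_i-u^iu,\qquad X_i=ze_i-u^ip,\qquad V_i=Y_i-\beta X_i.
\]
For $\beta=\mu$ these are the fields used in \cite{Li}. Each $X_i$ has the form
$Su$. Direct computation gives $\sum_i|Y_i|^2=2$ and
\[
 \sum_iY_i\cdot Y_i'=1+c^2,\qquad
 \sum_iY_i\cdot X_i'=z'+cz,\qquad
 \sum_iX_i\cdot X_i'=zz'+c.
\]
By \eqref{eq:Killing} and \eqref{eq:Q-formula},
\[
 \sum_iQ(V_i,V_i)=\sum_iQ(Y_i,Y_i)=-\iint(K+N)\delta^2.
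\]
We sum \eqref{eq:Q-stable} over the $V_i$ and use $1+c^2=\delta^2+2c$. The
result is
\begin{equation}\label{eq:summed}
 \iint K\delta^2\le
 \iint N\bigl[2c-\beta(1+c)(z+z')+\beta^2(zz'+c)\bigr].
\end{equation}
Now $(1+c)(z+z')=2\mu(1+c)+2Z-\delta Z$ and $\iint NZ=0$. Moreover,
\[
 \iint Nc=\nu_0\mu^2+\sum_{\ell\ge1}\nu_\ell\|u_\ell\|^2,
 \qquad
 \iint Nzz'=\nu_0\mu^2+\sum_{\ell\ge1}\nu_\ell\|\zeta_\ell\|^2.
\]
The coefficient of $\nu_0$ on the right of \eqref{eq:summed} is thus
\[
 (2-2\beta\mu+\beta^2)\mu^2-2\beta\mu+\beta^2\mu^2
 =-2\mu(\beta-\mu)(1-\beta\mu),
\]
and \eqref{eq:averaged} follows.
\end{proof}

\subsection{Comparison with the chordal distance}

For an orthogonal map one has $\delta=h$. We therefore expand the quartic term
in \eqref{eq:averaged} around a multiple of $h$.

\begin{proposition}\label{prop:sharp}
If $\mu\le\beta\le\frac32\mu$, then
\begin{equation}\label{eq:sharp}
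 2\nu_1\sigma^4+2\nu_0\mu(\beta-\mu)(1-\beta\mu)+\frac23\mu^2v
 \le(2-2\beta\mu+\beta^2)\sum_{\ell\ge1}\nu_\ell\|u_\ell\|^2.
\end{equation}
\end{proposition}

\begin{proof}
Put $\xi=\delta-\sigma^2h$. By \eqref{eq:Funk}, \eqref{eq:variance}, and
Lemma~\ref{lem:spectrum},
\[
 \iint Kh\delta=\sum_{\ell\ge1}\kappa_\ell\|u_\ell\|^2\ge2\nu_1\sigma^2,
 \qquad
 \iint Kh^2=\kappa_1=2\nu_1.
\]
Consequently
\begin{equation}\label{eq:quartic}
 \iint K\delta^2
 =\iint K\xi^2+2\sigma^2\iint Kh\delta-\sigma^4\iint Kh^2
 \ge\iint K\xi^2+2\nu_1\sigma^4.
\end{equation}

Because $\zeta$ has mean zero, $Z$ is orthogonal to every integrable function
of $x\cdot y$. The mean of $\delta$ in $y$ is $1-\mu z(x)$. These two facts give
\[
 \iint N\delta Z=\iint N\xi Z,
 \qquad
 \iint\xi Z=\iint\delta Z=2\int\zeta(1-\mu z)=-2\mu v.
\]
Completing the square in $\xi$, we obtain
\begin{align}
 \iint K\xi^2-\beta\iint N\delta Z
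 &=2\mu^2v+\iint\bigl[K\xi^2+(\mu-\beta N)\xi Z\bigr]\notag\\
 &\ge2\mu^2v-\iint\frac{(\mu-\beta N)^2}{4K}Z^2.\label{eq:square}
\end{align}
By \eqref{eq:kernels}, $d\le1$, and $3\pi/8<6/5$,
\begin{align*}
 \frac{(\mu-\beta N)^2}{4K}
 &\le\frac{3\pi}8\bigl(\mu^2d^3-2\mu\beta Nd^3+\beta^2N^2d^3\bigr)\\
 &\le\Bigl(\frac65\mu^2-\frac12\mu\beta\Bigr)d^2+\frac3{40}\beta^2.
\end{align*}
Write $v=v_1+v_+$ with $v_1=\|\zeta_1\|^2$. Since
$\iint(x\cdot y)\zeta\zeta'=v_1/3$,
\[
 \iint Z^2=2v,\qquad \iint d^2Z^2=\frac23v_1+v_+.
\]
Lemma~\ref{lem:spectrum} and \eqref{eq:nu1} also give
$\sum_{\ell\ge1}\nu_\ell\|\zeta_\ell\|^2\le\frac3{10}v_1+\frac15v_+$.
Let $\beta=k\mu$ with $1\le k\le\frac32$. Inserting these bounds in
\eqref{eq:square} yields
\begin{multline*}
 \iint K\xi^2-\beta\iint N\delta Z
 -\beta^2\sum_{\ell\ge1}\nu_\ell\|\zeta_\ell\|^2\\
 \ge\mu^2\Bigl(\frac65+\frac k3-\frac{9k^2}{20}\Bigr)v_1
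 +\mu^2\Bigl(\frac45+\frac k2-\frac{7k^2}{20}\Bigr)v_+.
\end{multline*}
Both brackets decrease on $[1,\frac32]$. At $k=\frac32$ they equal
$\frac{11}{16}$ and $\frac{61}{80}$, so the right side is at least
$\frac23\mu^2v$. Combining this with \eqref{eq:quartic} and \eqref{eq:averaged}
proves \eqref{eq:sharp}.
\end{proof}

\section{From the conservation law to the classification}
\label{sec:classification}

When $\sigma$ is small, the right side of \eqref{eq:sharp} could a priori be of
order $\sigma^2$, and the inequality would then carry no information. We now
show that the equation forces the low frequencies of $w$ to be smaller than
this.

\subsection{A commutator estimate}

\begin{proposition}\label{prop:commutator}
For every $\ell\ge1$,
\begin{equation}\label{eq:commutator}
 \mu^2\|w_\ell\|^2\le(2\ell+1)\,v\,\|w\|^2.
\end{equation}
If $\mu>0$ and $w\ne0$, then the number
\begin{equation}\label{eq:q}
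 q=\frac1{\|w\|^2}\sum_{\ell\ge1}\frac{\|w_\ell\|^2}{2\ell+1}
 \in\Bigl(0,\frac13\Bigr]
\end{equation}
satisfies
\begin{equation}\label{eq:q-bound}
 \mu^2q^2\le(1-2q)\,v.
\end{equation}
\end{proposition}

\begin{proof}
Let $e$ be a unit vector orthogonal to $p$, and put $f=u\cdot e$ and
$\phi=f_\ell$. The field $\phi\,(ze-fp)$ belongs to $\cH$ and is orthogonal to
$u$. By \eqref{eq:EL}, $\cB(f,\phi z)=\cB(z,\phi f)$. Since $z=\mu+\zeta$, this
says that
\begin{equation}\label{eq:conservation}
 \mu b_\ell\|f_\ell\|^2=\cB(\zeta,\phi f)-\cB(f,\phi\zeta)
 =\sum_{j,k\ge1}(b_j-b_k)I_{jk},
 \qquad I_{jk}=\int\phi\,\zeta_jf_k.
\end{equation}
Here $I_{jk}=0$ unless $|j-k|\le\ell$, because $\phi$ is a polynomial of degree
$\ell$. As $\zeta,f\in\cH$, it follows that $\sum_{j,k}(j+k)|I_{jk}|<\infty$.

Let $m=\|\phi\|_{L^\infty}\|\zeta\|\|f\|$. The function
\[
 F(t)=\sum_{j,k\ge1}e^{i(j-k)t}I_{jk}
 =\int\phi\,\Bigl(\sum_je^{ijt}\zeta_j\Bigr)\Bigl(\sum_ke^{-ikt}f_k\Bigr)
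\]
is a trigonometric polynomial of degree at most $\ell$, and $|F|\le m$ by
Cauchy--Schwarz. Bernstein's inequality bounds its derivative by $\ell m$. At
$t=0$ this gives
\[
 \Bigl|\sum_{j,k\ge1}(j-k)I_{jk}\Bigr|\le\ell m.
\]
By Lemma~\ref{lem:spectrum}, the numbers $\epsilon_j=b_j-j-\frac38$ satisfy
$|\epsilon_j|\le\frac18$ for $j\ge1$. Two more applications of Cauchy--Schwarz
give $|\sum_{j,k}(\epsilon_j-\epsilon_k)I_{jk}|\le m/4$. Hence
\eqref{eq:conservation} implies
\[
 \mu b_\ell\|f_\ell\|^2\le\bigl(\ell+\tfrac14\bigr)m\le b_\ell m.
\]
The addition theorem for spherical harmonics gives
$\|\phi\|_{L^\infty}\le\sqrt{2\ell+1}\,\|f_\ell\|$. Thus
$\mu^2\|f_\ell\|^2\le(2\ell+1)v\|f\|^2$. Summing over an orthonormal basis of
$p^\perp$ proves \eqref{eq:commutator}.

Suppose that $\mu>0$ and $w\ne0$. Then $v>0$ by \eqref{eq:commutator}, and
\[
 t_\ell=\frac{\mu^2\|w_\ell\|^2}{(2\ell+1)v\|w\|^2}\in[0,1],
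 \qquad
 \sum_{\ell\ge1}t_\ell=\frac{\mu^2q}v,
 \qquad
 \sum_{\ell\ge1}(2\ell+1)t_\ell=\frac{\mu^2}v.
\]
Therefore
\[
 \Bigl(\frac{\mu^2q}v\Bigr)^2
 =\sum_{\ell\ge1}t_\ell\Bigl(t_\ell+2\sum_{1\le j<\ell}t_j\Bigr)
 \le\sum_{\ell\ge1}(2\ell-1)t_\ell=\frac{\mu^2(1-2q)}v,
\]
which is \eqref{eq:q-bound}.
\end{proof}

\subsection{Vanishing of the mean and classification of stable cones}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:reduction}, the preceding results apply to the
restriction of $u$ to $\Sph^2$. Assume that $u$ is not constant, so that $\mu<1$
and $\sigma>0$. We show that $\mu=0$.

Suppose first that $0<\mu\le\frac23$. Take $\beta=\frac32\mu$ in
\eqref{eq:sharp}, discard the term containing $v$, and use $\nu_\ell\le\nu_1$.
This gives
\[
 2\nu_1\sigma^4+\nu_0\mu^2\Bigl(1-\frac32\mu^2\Bigr)
 \le\Bigl(2-\frac34\mu^2\Bigr)\nu_1\sigma^2,
\]
that is,
\[
 \nu_0\Bigl(1-\frac32\mu^2\Bigr)\le\frac54\nu_1\sigma^2.
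\]
For $\mu\le\frac23$ one has $1-\frac32\mu^2\ge\frac35\sigma^2$, so
$\frac35\nu_0\le\frac54\nu_1$. This is false, since
$\frac35\nu_0=\frac6{5\pi}>0.38$ and $\frac54\nu_1<0.375$.

Suppose next that $\frac23<\mu<1$. Take $\beta=1$ in \eqref{eq:sharp}, and put
$\gamma=3-2\mu$. In this range
\[
 \mu(1-\mu)^2=\frac{\mu}{(1+\mu)^2}\sigma^4\ge\frac6{25}\sigma^4,
 \qquad
 2\nu_1+\frac{12}{25}\nu_0=\pi-\frac{176}{25\pi}=0.9006\ldots>\frac9{10}.
\]
Define $q$ by \eqref{eq:q} if $w\ne0$, and let $q=0$ otherwise. Since
$\|u_\ell\|^2=\|\zeta_\ell\|^2+\|w_\ell\|^2$ for $\ell\ge1$,
Lemma~\ref{lem:spectrum} and \eqref{eq:sharp} give
\[
 \frac9{10}\sigma^4+\frac23\mu^2v<\gamma\Bigl(\frac3{10}v+q\|w\|^2\Bigr).
\]
Using $\sigma^4=\sigma^2(v+\|w\|^2)$, we rewrite this as
\[
 \Bigl(\frac35\mu-\frac7{30}\mu^2\Bigr)v
 <\Bigl(\gamma q-\frac9{10}\sigma^2\Bigr)\|w\|^2.
\]
The coefficient of $v$ increases on $[\frac23,1]$ and equals $\frac8{27}$ at
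$\mu=\frac23$. Hence $w\ne0$, $\gamma q>\frac9{10}\sigma^2$, and
\begin{equation}\label{eq:lower}
 \frac8{27}v<\Bigl(\gamma q-\frac9{10}\sigma^2\Bigr)\sigma^2.
\end{equation}
The positive numbers $\gamma q-\frac9{10}\sigma^2$ and
$\frac9{10}\sigma^2(1-2q)$ have sum $(\gamma-\frac95\sigma^2)q$. This sum is at
most $\mu q$, because
\[
 \gamma-\frac95\sigma^2-\mu=\frac95(\mu-1)\Bigl(\mu-\frac23\Bigr)\le0.
\]
The arithmetic--geometric mean inequality and \eqref{eq:q-bound} now give
\[
 \Bigl(\gamma q-\frac9{10}\sigma^2\Bigr)\frac9{10}\sigma^2(1-2q)
 \le\frac{\mu^2q^2}4\le\frac{(1-2q)v}4.
\]
So the right side of \eqref{eq:lower} is at most $\frac5{18}v$. Since
$\frac5{18}<\frac8{27}$, this is a contradiction.

Thus $\mu=0$ and $\sigma=1$. With $\beta=0$, inequality \eqref{eq:sharp} becomes
\[
 \sum_{\ell\ge2}(\nu_1-\nu_\ell)\|u_\ell\|^2\le0.
\]
By Lemma~\ref{lem:spectrum}, $u_\ell=0$ for all $\ell\ge2$. Hence $u(x)=Rx$ on
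$\Sph^2$ for some matrix $R$, and $|u|=1$ forces $R\in O(3)$.
\end{proof}

\section{Rigidity of minimizers}\label{sec:rigidity}

We pass from cones to minimizers by means of the extension problem. Identify
$\R^3$ with $\partial\R^4_+$, and let $G_r(x_0)\subset\R^4_+$ be the half-ball
with flat face $D_r(x_0)$. Consider maps $U\in H^1(G_r;\R^3)$ whose trace on
$D_r$ has values in $\Sph^2$. We call such a map a \emph{free boundary
minimizer} if $|U|\le1$ and $U$ minimizes the Dirichlet integral among the maps
of this class that agree with it outside a compact subset of $G_r\cup D_r$. Put
\[
 \Theta(U,x_0,r)=r^{-2}\int_{G_r(x_0)}|DU|^2.
\]
A point of the flat face is \emph{singular} if the trace has no continuous
representative near it. We use the following known results. For the first see
\cite{MillotSire,MillotPegon}; for the others see \cite{HardtLin,DuzaarSteffen}
and the account in \cite{MillotPegon}.

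\begin{enumerate}[label=(R\arabic*)]
\item If $u$ is minimizing in $\Omega$, its Poisson extension is a free boundary
minimizer in every half-ball whose flat face is compactly contained in $\Omega$.
Conversely, if the Poisson extension is a free boundary minimizer in every
half-ball, then $u$ is minimizing in every ball.
\item For a free boundary minimizer, $\Theta(U,x_0,r)$ is nondecreasing in $r$.
If it is constant on $(0,\infty)$, then $U$ is zero-homogeneous about $x_0$.
\item A sequence of free boundary minimizers in $G_r$ with bounded energy has a
subsequence that converges strongly in $H^1(G_\rho)$, for every $\rho<r$, to a
free boundary minimizer.
\item There are constants $\eps_0,C>0$ and $\theta,\alpha\in(0,1)$ with the
following property. If $U$ is a free boundary minimizer in $G_r(x_0)$ and
$\Theta(U,x_0,r)\le\eps_0$, then its trace has $C^{0,\alpha}$ seminorm at most
$Cr^{-\alpha}$ in $D_{\theta r}(x_0)$.
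\end{enumerate}

Let $U_*$ be the Poisson extension of $x/|x|$, and let
$\Theta_*=\Theta(U_*,0,1)$.

\begin{lemma}\label{lem:blowup}
Let $U_j$ be free boundary minimizers in $G_{r_j}$, where $r_j\to\infty$. Suppose
that there is $\Theta_0\in(0,\infty)$ with $\Theta(U_j,0,r)\to\Theta_0$ for every
$r>0$. Then $\Theta_0=\Theta_*$. Along a subsequence, $U_j\to RU_*$ in $H^1(G_r)$
for every $r$, with $R\in O(3)$. For large $j$ in this subsequence, the trace of
$U_j$ is continuous near $\Sph^2$ and has degree $\det R$ on $\Sph^2$.
\end{lemma}

\begin{proof}
By (R3), a subsequence converges to a map $U$ that is a free boundary minimizer
in every half-ball and has $\Theta(U,0,r)\equiv\Theta_0$. Thus $U$ is
nonconstant, and it is zero-homogeneous by (R2). It is bounded and harmonic, so
it is the Poisson extension of its trace. By (R1), Lemma~\ref{lem:min-stable},
and Theorem~\ref{thm:main}, $U=RU_*$.

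The map $U_*$ is smooth up to the boundary away from the origin. Hence there is
$\rho>0$ with $\Theta(U_*,x,\rho)\le\eps_0/2$ for all $x\in\Sph^2$. By strong
convergence, $\Theta(U_j,x,\rho)\le\eps_0$ for all $x\in\Sph^2$ and large $j$.
By (R4) and the Arzel\`a--Ascoli theorem, the traces converge uniformly to
$Rx/|x|$ in a neighborhood of $\Sph^2$. This gives the last assertion.
\end{proof}

The next estimate follows the projection argument of Hardt, Kinderlehrer, and
Lin \cite{HKL}.

\begin{lemma}\label{lem:universal}
If $u$ is minimizing in $D_{4r}$, then its Poisson extension satisfies
$\Theta(U,0,r)\le C$, where $C$ is universal.
\end{lemma}

\begin{proof}
By scaling we may take $r=1$. For $a\in D_{1/2}$, let
$\Pi_a:\overline{D_1}\setminus\{a\}\to\Sph^2$ be the retraction along the rays
issuing from $a$. It satisfies
$|\Pi_a(y_1)-\Pi_a(y_2)|\le C|y_1-y_2|/|y_1-a|$, and therefore
\begin{equation}\label{eq:projection}
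 \int_{D_{1/2}}|\Pi_a(y_1)-\Pi_a(y_2)|^2\dd a\le C|y_1-y_2|^2.
\end{equation}
Let $2\le s<t\le3$. Choose $0\le\eta\le1$ with $\eta=0$ in $D_s$, $\eta=1$
outside $D_{(s+t)/2}$, and $|D\eta|\le C/(t-s)$. For almost every $a$, the map
$\Pi_a(\eta u)$ is a competitor for $u$ in $D_t$. Averaging in $a$ and using
\eqref{eq:projection}, we get $E(u;D_t)\le CE(\eta u;D_t)$. Moreover,
\[
 |\eta(x)u(x)-\eta(y)u(y)|^2
 =(\eta(x)-\eta(y))^2+\eta(x)\eta(y)|u(x)-u(y)|^2,
\]
and the last term vanishes if $x$ or $y$ lies in $D_s$. Hence, with a universal
$C_1>1$,
\[
 E(u;D_t)\le C_1\bigl(E(u;D_t)-E(u;D_s)\bigr)+\frac{C_1}{(t-s)^2},
\]
or equivalently $E(u;D_s)\le(1-C_1^{-1})E(u;D_t)+(t-s)^{-2}$. We iterate this
along the radii $3-\tau^j$, $j\ge0$, where $1-C_1^{-1}<\tau^2<1$ and $\tau>0$.
Since $E(u;D_3)<\infty$, the iteration gives $E(u;D_2)\le C$.

Take $\chi\in C_c^\infty(D_2)$ with $\chi=1$ in $D_{3/2}$. The Poisson extension
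of $\chi u$ has Dirichlet integral $\cE(\chi u,\chi u)\le C(E(u;D_2)+1)$. The
Poisson extension of $(1-\chi)u$ has universally bounded gradient in $G_1$.
Their sum is $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimizers}]
(i) Let $x_0$ be a singular point of a free boundary minimizer $U$. By (R2) and
(R4), the density $\lim_{r\downarrow0}\Theta(U,x_0,r)$ exists and is at least
$\eps_0$. Thus Lemma~\ref{lem:blowup} applies to $U(x_0+\rho_j\,\cdot)$ for every
sequence $\rho_j\downarrow0$. It shows that the density equals $\Theta_*$, and
that every limit of the rescaled traces has the form \eqref{eq:hedgehog}. If
other singular points $x_j$ converged to $x_0$, the choice $\rho_j=|x_j-x_0|$
would contradict the continuity assertion of the lemma. So $x_0$ is isolated.
The degree on small spheres around $x_0$ is then independent of the radius, and
it equals $\pm1$ by the lemma. In view of (R1), this proves (i).

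(ii) Let $u$ be nonconstant and minimizing in every ball, with Poisson extension
$U$. By (R2) and Lemma~\ref{lem:universal}, the limit
\[
 \Theta_\infty=\lim_{r\to\infty}\Theta(U,x,r)
\]
is finite and positive. It does not depend on $x$, because
$G_r(x)\subset G_{r+|x-y|}(y)$. Apply Lemma~\ref{lem:blowup} to
$U(\rho_j\,\cdot)$ with $\rho_j\to\infty$. We find that $\Theta_\infty=\Theta_*$,
and that $u$ is continuous with degree $\pm1$ on some large sphere. Hence $u$
has a singular point $x_0$ inside this sphere. By the proof of (i) and
monotonicity,
\[
 \Theta_*\le\Theta(U,x_0,r)\le\Theta_\infty=\Theta_*
 \qquad\text{for all }r>0.
\]
So $u$ is zero-homogeneous about $x_0$. Lemma~\ref{lem:min-stable} and
Theorem~\ref{thm:main} give $u=R(x-x_0)/|x-x_0|$.

For the converse it suffices to find one free boundary minimizer with a singular
point. Indeed, its blow-up is $RU_*$ and is a free boundary minimizer in every
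half-ball. Then $x/|x|$ is minimizing in every ball by (R1), and so are its
translates and orthogonal images.

Let $S_i$ be the reflection of $\R^3$ that reverses the $i$th coordinate.
Consider the maps $U:\R^3\times(0,1)\to\overline{D_1}$ of class $H^1$ on bounded
sets such that
\[
 |U(\cdot,0)|=1,\qquad U(x+e_i,t)=S_iU(x,t)\quad(i=1,2,3),
\]
where $e_1,e_2,e_3$ is the standard basis. This class contains $F/|F|$, where
\[
 F(x)=(\sin\pi x_1,\sin\pi x_2,\sin\pi x_3).
\]
The direct method gives a map $U$ minimizing $\int_{(0,1)^4}|DU|^2$ in the class.
It is a free boundary minimizer in every half-ball of radius $1/4$, since a local
competitor can be projected onto $\overline{D_1}$ and then extended
equivariantly. The reflections $S_i$ define a vector bundle of rank three over
$\R^3/\mathbb Z^3$, and $F$ is a section of it with exactly one zero, which is
transverse. The mod~$2$ Euler number of the bundle is therefore nonzero, and
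every continuous section vanishes somewhere. Hence the trace of $U$ has a
singular point.

(iii) Suppose that no such constant exists. After translating and rescaling, we
obtain maps $u_j$ that are minimizing in $D_{r_j}$, with $r_j\to\infty$, and
singular at $0$ and at some $x_j\in\Sph^2$. We may assume that
$x_j\to x_\infty$. By Lemma~\ref{lem:universal} and (R3), a subsequence of the
extensions converges to a map $U$ that is a free boundary minimizer in every
half-ball. By (R4) and strong convergence,
\[
 \Theta(U,0,r)\ge\eps_0,\qquad \Theta(U,x_\infty,r)\ge\eps_0
 \qquad\text{for all }r>0.
\]
By (R1) and (ii), however, $U$ is smooth up to the boundary except at one point
at most. So one of these two quantities tends to zero as $r\downarrow0$, a
contradiction.
\end{proof}

\begingroup
\small
\begin{thebibliography}{99}

\bibitem{AlmgrenLieb}
F.~J. Almgren, Jr. and E.~H. Lieb,
\emph{Singularities of energy minimizing maps from the ball to the sphere:
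examples, counterexamples, and bounds},
Ann. of Math. (2) \textbf{128} (1988), 483--530.

\bibitem{BCL}
H.~Brezis, J.-M. Coron, and E.~H. Lieb,
\emph{Harmonic maps with defects},
Comm. Math. Phys. \textbf{107} (1986), 649--705.

\bibitem{DaLioRiviere}
F.~Da Lio and T.~Rivi\`ere,
\emph{Three-term commutator estimates and the regularity of $1/2$-harmonic maps
into spheres},
Anal. PDE \textbf{4} (2011), 149--190.

\bibitem{DLLM}
B.~Deng, J.~Li, Y.~Liu, and X.-N. Ma,
\emph{Global minimality and rigidity of the constraint map vortex},
preprint, 2026, arXiv:2608.24805.

\bibitem{DuzaarSteffen}
F.~Duzaar and K.~Steffen,
\emph{A partial regularity theorem for harmonic maps at a free boundary},
Asymptotic Anal. \textbf{2} (1989), 299--343.

\bibitem{GGZ}
M.~Gianocca, A.~Guerra, and D.~Ziener,
\emph{Minimizing tangent maps into complex projective space},
preprint, 2026, arXiv:2610.13214.

\bibitem{HKL}
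R.~Hardt, D.~Kinderlehrer, and F.-H. Lin,
\emph{Stable defects of minimizers of constrained variational principles},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{5} (1988), 297--322.

\bibitem{HardtLin}
R.~Hardt and F.-H. Lin,
\emph{Partially constrained boundary conditions with energy minimizing mappings},
Comm. Pure Appl. Math. \textbf{42} (1989), 309--334.

\bibitem{LenzmannSchikorra}
E.~Lenzmann and A.~Schikorra,
\emph{On energy-critical half-wave maps into $\mathbb S^2$},
Invent. Math. \textbf{213} (2018), 1--82.

\bibitem{Li}
X.~Li,
\emph{Optimal regularity of stable harmonic maps to spheres},
preprint, 2026, arXiv:2608.20272.

\bibitem{LinWang}
F.-H. Lin and C.-Y. Wang,
\emph{Stable stationary harmonic maps to spheres},
Acta Math. Sin. (Engl. Ser.) \textbf{22} (2006), 319--330.

\bibitem{MazowieckaSchikorra}
K.~Mazowiecka and A.~Schikorra,
\emph{Fractional div-curl quantities and applications to nonlocal geometric
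equations},
J. Funct. Anal. \textbf{275} (2018), 1--44.

\bibitem{MillotPegon}
V.~Millot and M.~Pegon,
\emph{Minimizing $1/2$-harmonic maps into spheres},
Calc. Var. Partial Differential Equations \textbf{59} (2020), Paper No.~55.

\bibitem{MPS}
V.~Millot, M.~Pegon, and A.~Schikorra,
\emph{Partial regularity for fractional harmonic maps into spheres},
Arch. Ration. Mech. Anal. \textbf{242} (2021), 747--825.

\bibitem{MillotSire}
V.~Millot and Y.~Sire,
\emph{On a fractional Ginzburg--Landau equation and $1/2$-harmonic maps into
spheres},
Arch. Ration. Mech. Anal. \textbf{215} (2015), 125--210.

\bibitem{Moser}
R.~Moser,
\emph{Intrinsic semiharmonic maps},
J. Geom. Anal. \textbf{21} (2011), 588--598.

\bibitem{Nakajima}
T.~Nakajima,
\emph{Stability and singularities of harmonic maps into $3$-spheres},
Nonlinear Anal. \textbf{64} (2006), 1401--1414.

\bibitem{SchoenUhlenbeck}
R.~Schoen and K.~Uhlenbeck,
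\emph{Regularity of minimizing harmonic maps into the sphere},
Invent. Math. \textbf{78} (1984), 89--100.

\bibitem{SteinWeiss}
E.~M. Stein and G.~Weiss,
\emph{Introduction to Fourier Analysis on Euclidean Spaces},
Princeton University Press, 1971.

\end{thebibliography}
\endgroup

\end{document}
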